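\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Main Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\setlist{topsep=3pt,itemsep=1pt}
\def\C{\mathbb{C}}\def\R{\mathbb{R}}\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}
\def\fg{\mathfrak{g}}\def\fh{\mathfrak{h}}\def\fl{\mathfrak{l}}
\def\fm{\mathfrak{m}}\def\fp{\mathfrak{p}}\def\fu{\mathfrak{u}}
\def\fz{\mathfrak{z}}\def\fn{\mathfrak{n}}
\def\cV{\mathcal{V}}\def\cL{\mathcal{L}}\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}\def\cO{\mathcal{O}}\def\cF{\mathcal{F}}
\def\cK{\mathcal{K}}\def\cB{\mathcal{B}}\def\bO{\mathbb{O}}
\def\sq{\mathsf{q}}\def\st{\mathsf{t}}\def\sM{\mathsf{M}}
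\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Sol}{Sol}\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Specm}{Specm}

\title{Affine cells, heat kernels and associated varieties\\
of simple affine vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the associated variety of the simple affine vertex algebra of every
simple Lie algebra at every level. It is always irreducible, and at a rational
level above the critical one it is the closure of an explicit Jordan class. This
proves a conjecture of Shan, Yan and Zhao and extends it to the non-simply-laced
types. We also find all parabolic subalgebras for which the Feigin--Frenkel
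homomorphism realizes the simple affine vertex algebra.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Let $\fg$ be a simple Lie algebra with adjoint group $G$ and normalized invariant
form $\kappa_0$, and let $\cV_\kappa(\fg)$ be the simple quotient of the universal
affine vertex algebra $\cV^\kappa(\fg)$ of level $\kappa=k\kappa_0$. Its
\emph{associated variety} $X_{\cV_\kappa(\fg)}$ \cite{A1} is a closed $G$-stable
cone in $\fg^*\simeq\fg$. It equals $\fg$ if $k+h^\vee\notin\Q_{\geq0}$
\cite{GK}, the nilpotent cone at the critical level, and a nilpotent orbit
closure at an admissible level, see \cite{A2}. The levels that remain are the
non-admissible ones with $k+h^\vee\in\Q_{>0}$.

Arakawa and Moreau \cite{AM} discovered that closures of Dixmier sheets occur at
some of these levels. Arakawa, Futorny and K\v{r}i\v{z}ka \cite{AFK} explained
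this by a free field realization, and computed $X_{\cV_\kappa(\fg)}$ at certain
levels attached to parabolic subalgebras with commutative nilradical. Shan, Yan
and Zhao then conjectured a formula for simply-laced $\fg$, first at integer
levels \cite{SYZ1} and later at all rational levels above the critical one
\cite{SYZ2}. Recently Jin \cite{Jin} proved it in type $A$. Adamovi\'c, Dai and
Sun \cite{ADS} classified the levels at which $X_{\cV_\kappa(\fg)}$ is nilpotent,
and found the variety at these levels in rank at most six and for $E_7$, $E_8$.
Jiang, Song and Wu \cite{JSW} determined the weights and multiplicities of the
generators of the maximal ideal of $\cV^\kappa(\fg)$.

In this paper we compute $X_{\cV_\kappa(\fg)}$ in all types and at all levels,
by an argument which does not depend on the type.
\smallskip

Let $k+h^\vee=p/q>0$ in lowest terms. We identify a Cartan subalgebra $\fh$ with
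$\fh^*$ by means of the form $(k+h^\vee)\kappa_0$. For a root $\alpha$, let
$\alpha^\sharp$ be the smallest positive integer multiple of $\alpha$ which is an
integer multiple of $\alpha^\vee$. The vectors $\alpha^\sharp$ are the roots of a
simple Lie algebra $\fg^\sharp$ with Cartan subalgebra $\fh$, isomorphic to $\fg$
or to its Langlands dual. Levi subalgebras $\fl\supset\fh$ of $\fg$ correspond to
Levi subalgebras $\fl^\sharp\supset\fh$ of $\fg^\sharp$. Every nilpotent orbit of
$\fg^\sharp$ contains a distinguished nilpotent element of some $\fl^\sharp$, with
neutral element $h\in\fh\cap[\fl^\sharp,\fl^\sharp]$. The pair $(\fl,h)$ is unique
up to the Weyl group, and we call it the \emph{Bala--Carter pair} of the orbit.
We say that the orbit is \emph{small} if
\[
 |\alpha(h)|<2\quad\text{for all roots $\alpha$ of $\fl$}.
\]

\begin{maintheorem}[Theorem \ref{thm:main}]\label{mainA}
Let $k+h^\vee\in\Q_{>0}$. There is a small orbit $\bO$ of $\fg^\sharp$ whose
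closure contains all small orbits. Let $(\fl,h)$ be its Bala--Carter pair, and
let $\cO_\fl$ be the dense orbit in the associated variety of the maximal ideal of
$U([\fl,\fl])$ with infinitesimal character $h/2$. Then
\[
 X_{\cV_\kappa(\fg)}=\overline{G.(\fz(\fl)+\cO_\fl)}.
\]
Consequently, $X_{\cV_\kappa(\fg)}$ is irreducible for every $k\in\C$.
\end{maintheorem}

For simply-laced $\fg$ we have $\alpha^\sharp=p\alpha=q\alpha^\vee$. The small
orbits are then those of cyclotomic level at most $p$ in the sense of \cite{SYZ1},
and $\cO_\fl$ is given by the covering duality of \cite{GLLS}, as defined in
\cite[Section 2.3]{SYZ2}. So in this case Main Theorem \ref{mainA} is the
conjecture of \cite{SYZ1,SYZ2}.

The second result concerns arbitrary quotients. For simple vertex algebras, the
equality in it was conjectured by Arakawa, see \cite{A3,AM}.

\begin{maintheorem}[Theorem \ref{thm:zhu}]\label{mainB}
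Let $k+h^\vee\in\Q_{>0}$ and let $\cV$ be a quotient of $\cV^\kappa(\fg)$ with Zhu
algebra $A(\cV)$. Then $X_\cV$ is a finite union of closures of Jordan classes,
and $X_\cV=\Specm\gr A(\cV)$.
\end{maintheorem}

The third one extends the simplicity statement of \cite[Main Theorem B]{AFK} to
all parabolic subalgebras.

\begin{maintheorem}[Theorem \ref{thm:free}]\label{mainC}
Let $k+h^\vee\in\Q_{>0}$ and let $\fm$ be the Levi factor of a parabolic
subalgebra. The Feigin--Frenkel homomorphism from $\cV^\kappa(\fg)$ to the tensor
product of a Weyl vertex algebra with the simple affine vertex algebra of $\fm$
has simple image if and only if $\bO$ meets $\fm^\sharp$.
\end{maintheorem}

The proofs use no formulas for singular vectors. We regard the numerator of a
character as a solution of the heat equation which is non-negative on an alcove.
For a finite Kazhdan--Lusztig cell, the Harnack inequality bounds its rate of
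decay by the length of the neutral element attached to the cell. On the other
hand, each irreducible component of $X_{\cV_\kappa(\fg)}$ produces a finite cell
for a Levi subalgebra. Comparing the rates of decay identifies this Levi
subalgebra with $\fl$, and the leading term of the asymptotics identifies the
orbit $\cO_\fl$.

Several ingredients have predecessors. The role of affine cells was proposed in
\cite{SYZ1,SYZ3}, see also \cite{DF}. Asymptotics of characters at admissible
levels go back to Kac and Wakimoto \cite{KW}, and growth estimates are used in
\cite{ADS}. The use of the Feigin--Frenkel homomorphism comes from \cite{AFK}. It
is shown in \cite{ADS} that a semisimple point of the associated variety brings
with it the center of its centralizer, and that for a maximal Levi subalgebra the
presence of this center is equivalent to the simplicity of the image;
Proposition \ref{prop:levi} extends this to arbitrary points. Proposition
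\ref{prop:nilp} is an analogue of the way Barbasch and Moy \cite{BMo} detect wave
front sets of $p$-adic groups.

The ground field is $\C$, and all varieties are reduced.


\section{Affine Kac--Moody algebras, cells and heat kernels}

In this section we attach a nilpotent orbit to a level and estimate the
characters of the simple modules that belong to finite cells.

\subsection{Levels and dual Lie algebras}

Since we pass to Levi subalgebras, we allow $\fg$ to be semisimple, possibly
zero. Let $\Delta\supset\Delta_+$, $W$ and $\rho$ have their usual meaning and let
$\kappa_\fg$ be the Killing form. Throughout the paper we assume that
\[
 (\cdot\,,\cdot)=\kappa+\tfrac12\kappa_\fg
\]
is a positive rational multiple of $\kappa_\fg$ on each simple ideal. We use this
form to identify $\fg$ with $\fg^*$ and $\fh$ with $\fh^*$. The weight lattice
$P$, the coweight lattice $P^\vee$ and the coroot lattice $Q^\vee$ then lie in one
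Euclidean space $\fh_\R$. If $\fm$ is a standard Levi subalgebra, all our
constructions apply to $\fm'=[\fm,\fm]$ with the restriction of $(\cdot\,,\cdot)$.

For $\alpha\in\Delta$ write $(\alpha^\vee,\alpha^\vee)/2=p_\alpha/q_\alpha$ in
lowest terms, so that $\alpha^\sharp=p_\alpha\alpha=q_\alpha\alpha^\vee$. On each
simple ideal either $p_\alpha$ or $q_\alpha$ is constant. Hence the
$\alpha^\sharp$ form a root system with Weyl group $W$. Let $\fg^\sharp$ be its
Lie algebra and $Q^\sharp$ its root lattice. The lattice dual to $Q^\sharp$ is
$\Xi=P+P^\vee$. The groups
\[
 W^\sharp=W\ltimes Q^\sharp\ \subset\ \widehat W=W\ltimes Q^\vee\ \subset\
 \widetilde W=W\ltimes P^\vee
\]
act on $\fh_\R$. The first two are affine Weyl groups with fundamental alcoves
\[
 A^\sharp=\{x;\ 0<\alpha(x)<q_\alpha\text{ for }\alpha\in\Delta_+\}\ \supset\
 A=\{x;\ 0<\alpha(x)<1\text{ for }\alpha\in\Delta_+\}.
\]
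For $\lambda\in\overline{A^\sharp}$, let $w_\lambda$ be the longest element of the
stabilizer $W^\sharp_\lambda$. Every $\mu\in\Xi$ can be written as
\begin{equation}\label{eq:gyl}
 \mu=gy\lambda,\qquad g\in\widetilde W,\quad A\subset gA^\sharp,\quad
 \lambda\in P\cap\overline{A^\sharp},\quad
 y\in W^\sharp\text{ longest in }yW^\sharp_\lambda .
\end{equation}
These conditions are understood whenever we write $gy\lambda$. In particular
$\rho=y_0\lambda_0$ with $g=1$, and for $\mu\in\widetilde W\rho$ we always take
$\lambda=\lambda_0$.

\subsection{Springer representations and cells}

For a reflection subgroup $W'\subset W$, the product of the positive roots of $W'$
generates a simple $W$-module $j_{W'}^W\sgn$, which contains the sign character of
$W'$ exactly once. The stabilizer of $\xi\in\fh_\R$ in $W$ is denoted by $W_\xi$.

Let $e$ be a nilpotent element of a reductive Lie algebra, with orbit $\cO$ and
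neutral element $h\in\fh$. Let $H(e)=H_*(\cB_e)$ be the homology of its Springer
fiber, with the Weyl group action for which $H_0$ is trivial. The Springer
correspondence assigns an orbit, the \emph{support}, to each simple module of the
Weyl group. We write $E_\cO$ for the module attached to the trivial local system
on $\cO$. We need the following facts.
\begin{enumerate}[label=(S\arabic*)]
\item The support of each constituent of $H(e)$ contains $e$ in its closure. If
$e\in\overline{\cO'}$, then $E_{\cO'}$ occurs in $H(e)$ \cite{BM}.
\item If $e$ lies in a Levi subalgebra $\fm$, then
$H(e)\simeq\Ind_{W_\fm}^WH^\fm(e)$ \cite{L3}.
\item If $H(e)$ contains the sign character of $W_\xi$, then a conjugate of $e$
lies in the sum of the positive eigenspaces of $\ad\xi$. If $e$ is distinguished,
then it is even, $E_\cO=j_{W_h}^W\sgn$, and the sign character of $W_h$ occurs
exactly once in $H(e)$ \cite{BM}.
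\item If $\xi\in\fh_\R$ is rational and a conjugate of $e$ lies in the sum of the
eigenspaces of $\ad\xi$ with eigenvalues $\geq1$, then $|\xi|\geq|h/2|$, with
equality only for $\xi\in Wh/2$ \cite{Ke,He}. In particular, orbits in
$\overline\cO\setminus\cO$ have neutral elements strictly shorter than $h$.
\end{enumerate}

Let $C_w=\sum_xP_{x,w}(1)x$ be the Kazhdan--Lusztig basis of $\C[W^\sharp]$. Its
structure constants are non-negative. The preorders $\leq_L,\leq_R,\leq_{LR}$ are
normalized so that $1$ is the largest element. Thus $y$ is longest in
$yW^\sharp_\lambda$ if and only if $y\leq_Lw_\lambda$. Lusztig's bijection
\cite{L2} assigns to the two-sided cell of $w$ a nilpotent orbit
$\cO_w\subset\fg^\sharp$, whose dominant neutral element we denote by $h_w$.

Let $s$ be a character of $Q^\sharp$, viewed as a point of the adjoint torus of
$\fg^\sharp$. Let $\fg^\sharp_s$ be its centralizer, with Weyl group $W_s$. For a
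nilpotent $e\in\fg_s^\sharp$ we have the $W^\sharp$-module \cite{Ka}
\[
 \sM(s,e)=\sgn\otimes\Ind_{W_s\ltimes Q^\sharp}^{W^\sharp}H^{\fg_s^\sharp}(e),
\]
where $\gamma\in Q^\sharp$ acts on the homology by $s(\gamma)$ times the Chern
character of the line bundle of $\gamma$.
\begin{enumerate}[label=(C\arabic*)]
\item We have $z\leq_{LR}w$ if and only if $\cO_z\subset\overline{\cO_w}$
\cite{Be}. The two-sided cell of $w$ is finite if and only if $\cO_w$ is
distinguished \cite{L2}. If $z\leq_Lw$ and $z\sim_{LR}w$, then $z\sim_Lw$
\cite{L1}.
\item If $w$ is the longest element of a finite standard parabolic subgroup with
image $W'$ in $W$, then $a(w)=\ell(w)$ and $E_{\cO_w}=j_{W'}^W\sgn$ \cite{L1,L2}.
\item The element $C_z$ annihilates $\sM(s,e)$ unless $e\in\overline{\cO_z}$. If
the two-sided cell of $w$ is finite, then each composition factor of the left cell
module of $w$ occurs in some $\sM(s,e)$ with $e\in\cO_w$. This is the
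specialization at $1$ of the description of the modules of the asymptotic ring in
\cite[Sections 4, 5]{L2}, combined with (C1).
\item Let $W'$ be a standard parabolic subgroup of $W^\sharp$, and write
$w=w_1w_2$ with $w_1\in W'$ and $w_2$ shortest in $W'w$. If $z\sim_Rw$, then
$z_1\sim_Rw_1$ in $W'$ \cite{Ge}.
\end{enumerate}

\begin{lemma}\label{lem:based}
\begin{enumerate}[label=\roman*)]
\item If the set $H=\{z;\ z\sim_Ly,\ z\sim_Ry\}$ is finite, then the two-sided
cell of $y$ is finite.
\item If $w=w_\lambda$ lies in a finite two-sided cell, then
$E_{\cO_w}\otimes\sgn$ occurs at most once in the left cell module of $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the asymptotic ring, which is a based ring with basis $\st_z$ \cite{L1}.

i) The two-sided cell has finitely many left and right cells, and each of its left
cells meets each of its right cells. Choose a finite set $S$ meeting all these
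intersections. For $z\sim_{LR}y$ there are $a,b\in S$ such that $\st_a\st_z\st_b$
involves some $\st_{z'}$ with $z'\in H$. Then $\st_z$ occurs in
$\st_{a^{-1}}\st_{z'}\st_{b^{-1}}$, which leaves finitely many possibilities.

ii) Let $\Gamma$ be the left cell, $[\Gamma]$ its module, and
$\varepsilon=C_w/|W^\sharp_\lambda|$. Then $\varepsilon[\Gamma]$ is a quotient
algebra of $\varepsilon\C[W^\sharp]\varepsilon$ with basis $C_z$,
$z\in\Gamma\cap\Gamma^{-1}$. In the Hecke algebra the corresponding structure
constants are bar-invariant, divisible by the balanced Poincar\'e polynomial of
$W^\sharp_\lambda$, and of degree at most $a(w)=\ell(w)$. So they are constant
multiples of that polynomial, and $C_z/|W^\sharp_\lambda|\mapsto\st_z$ identifies
$\varepsilon[\Gamma]$ with a complexified based ring of finite rank. Such an
algebra is semisimple. By (C2) the space $\varepsilon(E_{\cO_w}\otimes\sgn)$ is
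one-dimensional, so it occurs at most once in the regular module.
\end{proof}

\subsection{The nilpotent orbit of a level}

For $\mu\in\Xi$, let $W(\mu)$ be the Weyl group of
$\{\alpha\in\Delta;\ \alpha(\mu)\in\Z\}$ and let $d_\mu$ be the product of the
positive roots in this set. If $\mu=gy\lambda$, then $W(\mu)$ is conjugate to the
image of $W^\sharp_\lambda$. By (C2), the orbit $\cO(\mu)=\cO_{w_\lambda}$ is
characterized by $E_{\cO(\mu)}=\C[W]d_\mu$. We define
\[
 \bO=\bO_\fg=\cO(\rho),
\]
and we denote by $\Gamma$ the left cell of $w_{\lambda_0}$. The orbit attached in
the same way to $\fm'$ is denoted by $\bO_\fm$. We show in Theorem \ref{thm:main}
that $\bO$ is the largest small orbit; for simply-laced $\fg$ this is
\cite[Theorem 4.2.1]{SYZ1}.

\begin{lemma}\label{lem:orbit}
Let $\mu\in\Xi$ and let $\fm$ be a standard Levi subalgebra.
\begin{enumerate}[label=\roman*)]
\item A nilpotent $e\in\fg^\sharp$ lies in $\overline{\cO(\mu)}$ if and only if
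$H(e)$ contains the sign character of $W(\mu)$.
\item We have $\cO(\mu)\subset\overline\bO$.
\item We have $\overline\bO\cap\fm^\sharp=\overline{\bO_\fm}$.
\end{enumerate}
\end{lemma}

\begin{proof}
i) The condition is necessary by (S1). If it holds, then $\sM(1,e)$ has a non-zero
$W^\sharp_\lambda$-invariant vector, because $Q^\sharp$ acts unipotently. So
$C_{w_\lambda}$ does not annihilate $\sM(1,e)$, and we apply (C3).

ii) Consider the polynomial
\[
 f(x)=\sum_{w\in W}\sgn(w)e^{2\pi i(w\rho,\mu)}d_\mu(wx)\in E_{\cO(\mu)}.
\]
For $v\in W(\rho)$ we have $v\rho-\rho\in Q^\sharp$, hence $f(vx)=\sgn(v)f(x)$. The
lowest order term at $z=\mu$ of
\[
 \sum_{w\in W}\sgn(w)e^{2\pi i(w\rho,z)}=\prod_{\alpha\in\Delta_+}2i\sin\pi\alpha(z)
\]
is a non-zero multiple of $d_\mu$. Applying the constant coefficient operator
$\partial(d_\mu)$ at $z=\mu$, we get $f(\rho)\neq0$. So $E_{\cO(\mu)}$ contains the
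sign character of $W(\rho)$, and (i) applies.

iii) Let $e\in\fm^\sharp$ be nilpotent. By (i), (S2) and Mackey's formula,
$e\in\overline\bO$ if and only if $H^\fm(e)$ contains the sign character of
$W_\fm\cap W(w\rho)$ for some $w\in W$. This group is the pointwise stabilizer of
$\fz(\fm)$ in a reflection group, so it is generated by reflections. It therefore
equals $W_\fm(\mu_w)$, where $\mu_w$ is the projection of $w\rho$ to $\fm'$. The
weight $\mu_w$ is integral, and $\mu_1$ is the Weyl vector of $\fm'$. Now use (i)
and (ii) for $\fm'$.
\end{proof}

\subsection{Characters of highest weight modules}

For $\mu\in\fh_\R$, let $\bar L(\mu)$ be the simple $\fg$-module of highest weight
$\mu-\rho$. Let $L(\mu)$ be the simple highest weight $\widehat\fg_\kappa$-module
with top component $\bar L(\mu)$. The Sugawara operator $L_0$ acts on the top
component by $(|\mu|^2-|\rho|^2)/2$. The \emph{numerator} of a module $M$ in
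category $\cO$ is $n_M=\sum_\mu n_M(\mu)\delta_\mu$, where $n_M(\mu)$ is the
coefficient in $\ch M$ of the character of the Verma module covering $L(\mu)$.

For $t>0$, put $\sq=e^{-1/t}$ and
\begin{gather*}
 \Phi_t(x)=(2\pi t)^{-\dim\fh/2}e^{-(x,x)/2t},\qquad
 K_M(x,t)=\sum_\mu n_M(\mu)\Phi_t(x-\mu),\\
 R(z)=\prod_{\alpha\in\Delta_+}(e^{\alpha(z)/2}-e^{-\alpha(z)/2}),\qquad
 \Pi(z,\sq)=\prod_{m\geq1}\det\nolimits_\fg(1-\sq^me^{\ad z}).
\end{gather*}
For a highest weight module $M$ and $\operatorname{Re}x\in A$, the character
converges and
\begin{equation}\label{eq:ch}
 \tr_Me^{(x-L_0)/t}=\frac{K_M(x,t)}{D(x,t)},\qquad
 D(x,t)=e^{-|\rho|^2/2t}\,\Phi_t(x)R(x/t)\Pi(x/t,\sq).
\end{equation}
We have $R(z)\Pi(z,\sq)=\Pi(0,\sq)\prod_{\alpha\in\Delta_+}\vartheta(\alpha(z),\sq)$,
where
\[
 \vartheta(u,\sq)=(e^{u/2}-e^{-u/2})\prod_{m\geq1}
 \frac{(1-\sq^me^u)(1-\sq^me^{-u})}{(1-\sq^m)^2}.
\]
As $t\to\infty$, we have the classical limits, locally uniform in $u$,
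\begin{equation}\label{eq:limits}
 t\,\vartheta(u/t,e^{-1/t})\to\frac{\sin\pi u}{\pi}=\frac{\vartheta(2\pi iu,0)}{2\pi i},
 \qquad \frac1t\log\Pi(0,e^{-1/t})\to-\frac{\pi^2}{6}\dim\fg .
\end{equation}

We extend functions on $W^\sharp$ linearly to $\C[W^\sharp]$ and define $c_y$ by
$c_y(C_z)=\delta_{y,z}$. The integral Weyl group of $L(gy\lambda)$ is
$gW^\sharp g^{-1}$, and the theorem of Kashiwara and Tanisaki
\cite[Theorem 1.1]{KT} reads
\begin{equation}\label{eq:KT}
 n_{L(gy\lambda)}=\sum_{w\in W^\sharp}c_y(w)\,\delta_{gw\lambda}.
\end{equation}
The right-hand side vanishes if $y\not\leq_Lw_\lambda$. The same theorem has the
following consequence. Let $\mu\in\fh_\R\cap\fm'$ and
$\zeta\in\fh_\R\cap\fz(\fm)$, and suppose that $\alpha(\mu+\zeta)\notin\Q$ for all
roots $\alpha$ outside $\fm$. Then
\begin{equation}\label{eq:generic}
 n_{L(\mu+\zeta)}\text{ is the translate by $\zeta$ of the numerator of the
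 $\widehat{\fm'}$-module $L(\mu)$,}
\end{equation}
since the two modules have the same integral roots.

The next lemma also follows from \cite[Section 4]{JSW}.

\begin{lemma}\label{lem:vacuum}
We have $y_0\in\Gamma$.
\end{lemma}

\begin{proof}
Let $e\in\bO$. Identify the homology of the flag variety of $\fg^\sharp$ with the
harmonic polynomials on $\fh$, on which $Q^\sharp$ acts by translations. The map
from $H(e)$ to this space is $W^\sharp$-equivariant, and its image contains
$E_\bO=\C[W]d_\rho$ \cite{HS}. The image is stable under all translations, since
$Q^\sharp$ is Zariski dense. Hence
\[
 \varphi(w)=\sgn(w)\,d_\rho(\rho-w^{-1}(0))
\]
is a matrix coefficient of $\sM(1,e)$. So is $\varphi'(w)=\varphi(wy_0^{-1})$. By
\eqref{eq:KT}, (C3) and (C1),
\[
 \Theta=\sum_{w\in W^\sharp}\varphi(w)\delta_{w\rho}
 =\sum_{z\in\Gamma}\varphi'(C_z)\,n_{L(z\lambda_0)}.
\]
The function $\varphi$ is right invariant under the stabilizer of $\rho$, and
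$\varphi(1)=d_\rho(\rho)\neq0$. Moreover, $\Theta$ is $W$-anti-invariant. So
$\Theta$ is a combination of numerators of Weyl modules in which the vacuum module
has a non-zero coefficient. As $L(\rho)$ occurs in no other Weyl module,
$n_{L(\rho)}$ appears on the right-hand side.
\end{proof}

\subsection{Decay of heat kernels}

Let $\cF$ be the space of functions on $W^\sharp$ which grow at most exponentially
in the length. Expanding $\prod C_{s_i}$ and $w=\prod(C_{s_i}-1)$ along a reduced
word gives $\sum_xP_{x,w}(1)\leq2^{\ell(w)}$ and $\sum_y|c_y(w)|\leq3^{\ell(w)}$.
So $c=\sum_yc(C_y)c_y$ lies in $\cF$ if and only if $y\mapsto c(C_y)$ does. For
$c\in\cF$ we set
\[
 K_c(\lambda,x,t)=\sum_{w\in W^\sharp}c(w)\Phi_t(x-w\lambda),\qquad K_y=K_{c_y}.
\]
This function solves the heat equation in $(x,t)$ and in $(\lambda,t)$, and
$K_c=\sum_yc(C_y)K_y$ converges absolutely. By \eqref{eq:KT},
\begin{equation}\label{eq:KLK}
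 K_{L(gy\lambda)}(x,t)=K_y(\lambda,g^{-1}x,t).
\end{equation}

We claim that $K_y\geq0$ for $\lambda,x\in\overline{A^\sharp}$. As $K_y$ is a
product over the simple ideals, we may suppose $\fg$ simple. Apply \eqref{eq:ch}
and \eqref{eq:KLK} to the Lie algebra with coroots $\alpha^\sharp$ at a large
integer level. The change of the form only rescales $t$, and the regular integral
weights become dense in $A^\sharp$ as the level grows. This proves the claim.

We shall use the parabolic Harnack inequality. If $u\geq0$ solves the heat equation
on $\Omega\times(0,\infty)$ with $\Omega$ open and connected, and $x,x'\in\Omega$,
then $u(x',t)\leq Cu(x,t+1)$ for all $t\geq1$, with $C$ independent of $t$.

\begin{proposition}\label{prop:harnack}
Let $\lambda\in\overline{A^\sharp}$ and let $y\leq_Lw_\lambda$ lie in a finite
two-sided cell. If $K_y(\lambda,x,t)=O(e^{-rt})$ as $t\to\infty$ for some
$x\in A^\sharp$, then $r\leq\pi^2|h_y|^2/2$.
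\end{proposition}

\begin{proof}
Let $\cF_+$ be the set of $c\in\cF$ with $c(C_z)\geq0$ for all $z$. It is stable
under $c\mapsto c(C_u\,\cdot)$ and $c\mapsto c(\cdot\,C_u)$. Let $\cF_r$ be the set
of $c\in\cF_+$ with $K_c=O(e^{-rt})$ at some point of $A^\sharp\times A^\sharp$. By
the Harnack inequality the bound then holds at every such point. If
$c,c'\in\cF_+$ and $c+c'\in\cF_r$, then $c\in\cF_r$.

We first show that $c_y\in\cF_r$. Put $c=c_y(\cdot\,C_{w_\lambda})\in\cF_+$. The
function $K_c(\cdot\,,x,t)$ is $W^\sharp_\lambda$-invariant, hence non-negative on a
fixed neighbourhood of $\lambda$. Its value at $\lambda$ is
$|W^\sharp_\lambda|K_y(\lambda,x,t)$. The Harnack inequality gives $c\in\cF_r$.
Since $c(C_y)>0$, we get $c_y\in\cF_r$.

Next, let $c\in\cF_r$ and let $s$ be a simple reflection. We show that
$c(C_s\,\cdot)\in\cF_r$. As $c_z(C_s\,\cdot)=0$ for $sz>z$, we may suppose that
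$c(C_z)=0$ for all such $z$. Then $c(C_sC_z)\geq c(C_z)$ for every $z$, that is
$c(s\,\cdot)\in\cF_+$. Since $K_{c(s\,\cdot)}(\lambda',x',t)=K_c(\lambda',sx',t)$,
the function $K_c(\lambda',\cdot\,,t)$ is non-negative on
$\overline{A^\sharp}\cup s\overline{A^\sharp}$ for $\lambda'\in A^\sharp$. The
Harnack inequality in the interior of this set gives $c(s\,\cdot)\in\cF_r$, as
required. The same argument works on the right. Therefore the linear span of
$\cF_r$ is a $W^\sharp$-bimodule, and it contains $c_z$ for all $z\geq_{LR}y$.

Let $u$ be the longest element of $W_{h_y}$. By (C2) and (S3) we have
$u\sim_{LR}y$. Let $\varphi$ be the character of $E_{\cO_y}\otimes\sgn$, pulled back
to $W^\sharp$. By (C3) we have $\varphi(C_z)=0$ unless $z\geq_{LR}y$, while
$c_z(C_u\,\cdot)=0$ unless $z\leq_{LR}y$. Hence
\[
 \psi=\varphi(C_u\,\cdot)=\sum_{z\sim_{LR}y}\varphi(C_z)\,c_z(C_u\,\cdot).
\]
The sum is finite, so $K_\psi=O(e^{-rt})$ at each point of
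$A^\sharp\times A^\sharp$. The function $\psi$ factors through $W$, and on
$W_{h_y}$ it is a non-zero constant. By Poisson summation, $K_\psi(\lambda',x',t)$
is a non-zero constant times
\[
 \sum_{\xi\in\Xi}e^{-2\pi^2|\xi|^2t}\sum_{w\in W}\psi(w)e^{2\pi i(\xi,x'-w\lambda')}.
\]
For $\xi=h_y/2$, the exponential $e^{2\pi i(\xi,x'-\lambda')}$ has a non-zero
coefficient. So $e^{-\pi^2|h_y|^2t/2}$ occurs in this series for general
$(\lambda',x')$, and the bound on $r$ follows.
\end{proof}

\begin{proposition}\label{prop:asymp}
Suppose that $\bO$ is distinguished, with neutral element $h$, and let
$y\in\Gamma$. There is $\epsilon>0$ such that
\[
 K_y(\lambda_0,x,t)=e^{-\pi^2|h|^2t/2}\big(F_y(x)+O(e^{-\epsilon t})\big)
\]
locally uniformly in $x\in\fh$, where $F_y$ is a non-zero combination of the
functions $e^{\pi i(wh,x)}$, $w\in W$, with polynomial coefficients.
\end{proposition}

\begin{proof}
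The numerators $n_{L(z\lambda_0)}$, $z\in\Gamma$, span a finite-dimensional
$W^\sharp$-module $\cK$, dual to the left cell module. By (C3), each eigencharacter
of $Q^\sharp$ on $\cK$ centralizes an element of $\bO$, so it has finite order.
Hence each $n\in\cK$ is given by quasi-polynomials on finitely many cosets of
$Q^\sharp$. Poisson summation gives an equality of distributions
\[
 n=\sum_\xi n^\xi,\qquad n^\xi\in\mathcal E_\xi=\C[\fh]\,e^{2\pi i(\xi,\cdot)}.
\]
Here $\xi$ runs over a lattice commensurable with $\Xi$, and the polynomials have
bounded degrees and bounded coefficients. The convolution of $n$ with $\Phi_t$ is
$\sum_\xi e^{t\nabla^2/2}n^\xi$, where $\nabla^2$ is the Laplacian.

Let $T_\xi$ be the space of $W_\xi\ltimes Q^\sharp$-equivariant maps
$\cK\to\mathcal E_\xi$. It contains $n\mapsto n^\xi$. A map in $T_\xi$ is determined
by its composition with the evaluation at $0$. Thus
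$\dim T_\xi\leq\dim\cK_s^{W_\xi}$, where $s$ is the character by which $Q^\sharp$
acts on $e^{2\pi i(\xi,\cdot)}$ and $\cK_s$ is the generalized eigenspace.

Suppose $T_\xi\neq0$. By (C3) and (S3), some $e\in\bO\cap\fg_s^\sharp$ lies in the
sum of the positive eigenspaces of $\ad\xi$. The eigenvalues of $\ad\xi$ on
$\fg^\sharp_s$ are integers. So by (S4) either $|\xi|>|h/2|$ or $\xi\in Wh/2$.

In the second case $s=1$, and (C3), (S3) and Lemma \ref{lem:based}\,(ii) give
$\dim T_\xi\leq1$. The operator $\nabla^2+4\pi^2|\xi|^2$ is locally nilpotent on
$\mathcal E_\xi$ and acts on $T_\xi$, so it acts there by zero. Hence
$e^{t\nabla^2/2}n^\xi=e^{-\pi^2|h|^2t/2}n^\xi$. This proves the expansion, and
$F_y\neq0$ by Proposition \ref{prop:harnack}.
\end{proof}


\section{Affine vertex algebras and their modules}

In this section we relate the leading term of a character to the Zhu algebra.

\subsection{Quotients of affine vertex algebras}

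If $\mathfrak a$ is one of $\fm$, $\fm'$, $\fz(\fm)$ for a standard Levi subalgebra
$\fm$, we write $\cV(\mathfrak a)$ for the universal affine vertex algebra of level
$(\cdot\,,\cdot)_{|\mathfrak a}-\frac12\kappa_{\mathfrak a}$ and $\cL(\mathfrak a)$
for its simple quotient. Thus $\cL(\fg)=\cV_\kappa(\fg)=L(\rho)$. The ideals of
$\cV(\fg)$ are its $\widehat\fg_\kappa$-submodules. For an ideal $I$, let
$X(I)\subset\fg$ be the associated variety of $\cV(\fg)/I$ and let $[I]$ be the
image of $I$ in the Zhu algebra $U(\fg)$ \cite{Z}.

For an ideal $J$ of $U(\fg)$, let $\Var J$ be the zero set of $\gr J$, and put
$\Var(\mu)=\Var\Ann\bar L(\mu)$. The $C_2$-algebra surjects onto the associated
graded of the Zhu algebra, so $\Var[I]\subset X(I)$. If $L(\mu)$ is a
$\cV(\fg)/I$-module, then $[I]$ annihilates $\bar L(\mu)$ and
$\Var(\mu)\subset\Var[I]$.

The following is a version of an argument of Duflo and Joseph; compare \cite{A4}.

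\begin{lemma}\label{lem:stable}
The space $\cK_I$ of possibly infinite linear combinations of numerators of simple
$\cV(\fg)/I$-modules $L(\mu)$, $\mu\in\Xi$, is stable under $\widetilde W$. If
$L(gy\lambda)$ is a $\cV(\fg)/I$-module and $z\sim_Ly$, then so is $L(g'z\lambda)$
for every $g'$ as in \eqref{eq:gyl}.
\end{lemma}

\begin{proof}
By triangularity, each function on $\Xi$ is uniquely a locally finite combination
of the $n_{L(\mu)}$, and $\cK_I$ is closed under pointwise limits. So it suffices to
apply generators of $\widetilde W$ to $n_M$, where $M=L(\mu)$ is a
$\cV(\fg)/I$-module.

Elements of $\widetilde W$ lift to automorphisms of $\widehat\fg_\kappa$. Twisting
by them preserves $\cV(\fg)/I$-modules, because $I$ is stable under $G$ and under
Li's operators $\Delta(\gamma,z)$ \cite{Li1}. This settles the elements that
preserve $A$.

Let $s$ be a simple reflection of $\widehat W$ and $f$ the corresponding negative
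Chevalley generator. If $f$ is locally nilpotent on $M$, then $sn_M=-n_M$.
Otherwise $M$ is free over $\C[f]$, and the twist of $M[f^{-1}]/M$ by $s$ lies in
category $\cO$ and has numerator $sn_M$. The module $M[f^{-1}]$ is smooth, and
$\ad f$ acts locally nilpotently on the span of the modes of $I$. So for $a\in I$,
$v\in M[f^{-1}]$ and large $N$,
\[
 f^Na_{(n)}v=\sum_j\binom Nj(\ad f)^j(a_{(n)})f^{N-j}v=0.
\]
Hence $I$ acts by zero on $M[f^{-1}]$, and $sn_M\in\cK_I$.

By \eqref{eq:KT}, we have $g'g^{-1}n_{L(gz\lambda)}=n_{L(g'z\lambda)}$. For a simple
reflection $s$ of $W^\sharp$ we also have
\[
 gC_sg^{-1}n_{L(gy\lambda)}=\sum_{z\leq_Lw_\lambda}c_y(C_sC_z)\,n_{L(gz\lambda)}.
\]
The second assertion follows from the definition of left cells.
\end{proof}

\begin{lemma}\label{lem:bound}
If $M=L(\mu)$, $\mu\in\fh_\R$, is a $\cV(\fg)/I$-module and $x\in A$, then
\[
 K_M(x,t)\leq Ct^{|\Delta_+|}K_{\cV(\fg)/I}(x,t)\qquad\text{for }t\geq1.
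\]
\end{lemma}

\begin{proof}
Filter $\cV(\fg)$ and the module induced from $\bar L(\mu)$ by the number of
negative modes. The non-negative modes preserve these filtrations. So for $a\in I$
and $v\in\bar L(\mu)$, the symbol of $a_{(-1)}v$ is the symbol of $a$ tensored with
$v$. Thus $\gr M$ is a quotient of $\gr(\cV(\fg)/I)\otimes\bar L(\mu)$. The
character of $\bar L(\mu)$ at $x/t$ is bounded by that of a Verma module, which is
$O(t^{|\Delta_+|})$. Now use \eqref{eq:ch}.
\end{proof}

\subsection{Primitive ideals and radial parts}

We recall three facts on $U(\fg)$, see \cite{Ja}.
\begin{enumerate}[label=(P\arabic*)]
\item Let $\nu$ be dominant for its integral roots. Then $J_\nu=\Ann\bar L(\nu)$ is
the unique maximal ideal with infinitesimal character $\nu$. Every prime ideal with
this infinitesimal character is $\Ann\bar L(w\nu)$, with $w$ in the integral Weyl
group and longest in $wW_\nu$. The variety $\Var(w\nu)$ is a nilpotent orbit
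closure, which depends only on $\nu+P$ and on the two-sided cell of $w$ in the
integral Weyl group \cite{BV,J2}.
\item The variety of a prime ideal is equidimensional (Gabber, see \cite{Bj}), and
every strictly larger ideal has a variety of smaller dimension.
\item Let $\cO$ be a nilpotent orbit, $\fn$ the nilradical of the Borel subalgebra,
and $b=|\Delta_+|-\frac12\dim\cO$. To the components $Y$ of $\cO\cap\fn$ are
attached polynomials $f_Y$ of degree $b$, which form a basis of a copy of $E_\cO$.
Let $N$ be a $\fg$-module in the BGG category whose associated variety lies in
$\overline\cO$. Then the Taylor series of $R\ch N$ at $0$ is
$\sum_Ym_Y(N)f_Y$ plus terms of higher degree, where $m_Y(N)$ is the multiplicity of
$N$ along $Y$ \cite{J1,Ho}.
\end{enumerate}

A holomorphic function $\psi$ near a point $z\in\fh$ with $R(z)\neq0$ extends to a
conjugation invariant germ $\widetilde\psi$ at $e^z$ in the simply connected group.
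For $u\in U(\fg)$, the \emph{radial part} of $u$ is the differential operator
$\rad(u)\psi=(u\widetilde\psi)_{|\fh}$. It satisfies $\rad(u)\ch N=\tr_N(ue^z)$ for
$N$ in the BGG category. For a two-sided ideal $J$, let $\Sol(J)$ be the $W$-module
of entire functions $F$ on $\fh$ with $\rad(u)(F/R)=0$ for all $u\in J$. For
example, $R\ch N\in\Sol(\Ann N)$.

\begin{lemma}\label{lem:sol}
If $\Var J$ consists of nilpotent elements, then the support of every simple
$W$-submodule $E$ of $\Sol(J)$ lies in $\Var J$.
\end{lemma}

\begin{proof}
Let $0\neq F\in E$, let $f$ be its lowest order term at $0$, and let $d_0$ be the
product of all positive roots. Since $J$ is $G$-stable, it annihilates the
invariant extension of $F/R$. Rescale the exponential coordinates and pass to the
limit. We find that the constant coefficient operators in $\gr J$ annihilate the
invariant germ on $\fg$ extending $f/d_0$.

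By Harish-Chandra's formula for radial parts, this property is kept when we apply
an operator from $S(\fh)^W$ to $f$. So we may suppose that $f$ is non-zero,
harmonic and of type $E$. The theorem of Hotta and Kashiwara \cite[Section 5]{HK}
says that the Fourier transform of the $\mathcal D$-module generated by this germ is
a multiple of the simple module attached to $E$ by the Springer correspondence. (For
instance, $f=d_0$ gives the zero orbit.) This Fourier transform has a generator
annihilated by $\gr J$, so it is supported on $\Var J$.
\end{proof}

\subsection{Leading terms of characters}

Let $M=L(\mu)=\bigoplus_{m\geq0}M_m$, with $M_0=\bar L(\mu)$. Each $M_m$ is a
quotient of the tensor product of $M_0$ with a finite-dimensional module, so its
associated variety lies in $\Var(\mu)$. For $x$ near $0$ we have the convergent
expansion
\begin{equation}\label{eq:layers}
 K_M(x,t)=e^{-|\mu|^2/2t}\,\Phi_t(x)\,\Pi(x/t,\sq)\sum_{m\geq0}\sq^m(R\ch M_m)(x/t).
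\end{equation}

\begin{proposition}\label{prop:leading}
Let $M=L(\mu)$ be a $\cV(\fg)/I$-module with $\Var(\mu)=\overline\cO$. Suppose that
\[
 K_M(x,t)=e^{-rt}\big(F(x)+O(e^{-\epsilon t})\big)
\]
locally uniformly on $\fh$, with $\epsilon>0$ and $F\neq0$. Then
\begin{enumerate}[label=\roman*)]
\item the function $z\mapsto F(z/2\pi i)$ lies in $\Sol([I])$;
\item the lowest order term of $F$ at $0$ generates the $W$-module $E_\cO$.
\end{enumerate}
\end{proposition}

\begin{proof}
i) For $a\in\fg$, let $a[n]$ be the modes of Zhu's field $e^uY(a,e^u-1)$. They make
$\cV(\fg)$ into the vacuum module again, and $I$ is homogeneous for the resulting
grading \cite{Z}. Put $Z(v)=\tr_M(o(v)e^z\sq^{L_0})$, where $o(v)$ is the mode of
degree zero. We have $[a_n,Y(v,1)]=\sum_{m\geq0}\frac{n^m}{m!}Y(a[m]v,1)$. Moving
$a_n$ around the trace gives Zhu's recursion \cite{Z,MTZ}: for $a$ of weight
$\alpha\in\Delta\cup\{0\}$ and $n\geq0$,
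\[
 Z(a[-n-1]v)=\delta_{\alpha,0}\delta_{n,0}\,\partial_aZ(v)
 +\sum_{m\geq0}(-1)^m\binom{n+m}m\phi_{\alpha,n+m}(z,\sq)\,Z(a[m]v).
\]
Here $u^{-1}+\sum_{j\geq0}\phi_{\alpha,j}u^j$ is the Laurent series of
$\vartheta(u+\alpha(z))/\big(\vartheta(u)\vartheta(\alpha(z))\big)$ if
$\alpha\neq0$, and of $\vartheta'(u)/\vartheta(u)$ if $\alpha=0$.

Applying the recursion to a PBW basis, we get differential operators $D_v(z,\sq)$
in $z$, independent of $M$, with $Z(v)=D_vZ(|0\rangle)$. Taking the lowest power of
$\sq$ for all Verma modules shows that $D_v(z,0)=\rad([v])$, where $[v]$ is the
image of $v$ in $U(\fg)$. By \eqref{eq:limits},
\[
 t^{-j-1}\phi_{\alpha,j}(x/t,e^{-1/t})\to(2\pi i)^{j+1}\phi_{\alpha,j}(2\pi ix,0)
\]
locally uniformly for $\operatorname{Re}x\in A$. By induction on the degree $d$ of
$v$, it follows that
\[
 t^{-d}D_v(x/t,e^{-1/t})\to(2\pi i)^dD_v(2\pi ix,0)
\]
as differential operators in $x$. By \eqref{eq:ch} and \eqref{eq:limits}, the
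character $\tr_Me^{(x-L_0)/t}$, multiplied by a suitable function of $t$, converges
to $F(x)/R(2\pi ix)$ locally uniformly on the same domain. For $v\in I$ we have
$Z(v)=0$, and the assertion follows in the limit.

ii) By \eqref{eq:layers} and (P3), the function $K_M(\cdot\,,t)$ has no terms of
degree less than $b$, and its term of degree $b$ is
\[
 e^{-|\mu|^2/2t}\,t^{-b}\,\Phi_t(0)\,\Pi(0,\sq)\sum_Y\sum_{m\geq0}\sq^mm_Y(M_m)f_Y.
\]
So $F$ has no terms of degree less than $b$, and its term of degree $b$ lies in
$E_\cO$. Suppose that this term is zero. Put $\sigma=\frac{\pi^2}6\dim\fg-r$. As the
$f_Y$ are linearly independent, we get
\begin{equation}\label{eq:small-growth}
 \limsup_{t\to\infty}\frac1t\log\sum_{m,Y}e^{-m/t}m_Y(M_m)\leq\sigma-\epsilon.
\end{equation}

A simple $\fg$-submodule $N$ of $M_m$ generates $M$. Hence $M_0$ is a quotient of
the tensor product of $N$ with a finite-dimensional module, and so
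$\sum_Ym_Y(N)\geq1$. The indecomposable injective objects of the BGG category have
bounded length. Therefore the length of $M_m$ is at most a constant times the
length of its socle, and so at most a constant times $\sum_Ym_Y(M_m)$. Thus the
bound \eqref{eq:small-growth} also holds for
$S(t)=\sum_me^{-m/t}\operatorname{length}(M_m)$.

Let $x\in A$ with $F(x)\neq0$, and put $\theta=\max_\alpha\alpha(x)$. The weights of
$M_m$ take values at most $(\mu-\rho,x)+m\theta$ on $x$. Bounding each composition
factor by a Verma module, we obtain
\[
 \tr_Me^{(x-L_0)/t}\leq Ct^{|\Delta_+|}S\big(t/(1-\theta)\big).
\]
By \eqref{eq:ch} and \eqref{eq:limits}, the left-hand side is $e^{\sigma t+o(t)}$.
Hence $\sigma\leq(\sigma-\epsilon)/(1-\theta)$. This is false for $x$ close to $0$.
\end{proof}


\section{Associated varieties of affine vertex algebras}

We reduce the study of an associated variety to its nilpotent points, detect these
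by highest weight modules, and then treat the simple quotient.

\subsection{Reduction to Levi subalgebras}

\begin{lemma}\label{lem:etale}
Let $\phi\colon V\to B$ be a homomorphism of finitely strongly generated vertex
algebras and $I$ an ideal of $V$. Let $\chi\colon B\to\C$ be the evaluation at a
point of $X_B$ where the morphism of associated schemes is unramified. If $\chi$
vanishes on $\phi(I)$, then it vanishes on the ideal of $B$ generated by $\phi(I)$.
\end{lemma}

\begin{proof}
This ideal is spanned by the elements $b_{(n)}c$ with $b\in B$, $c\in\phi(I)$ and
$n\in\Z$. As $\chi$ vanishes on the image of the translation operator,
skew-symmetry gives $\chi(b_{(n)}c)=\pm\chi(c_{(n)}b)$. The functional
$\chi\circ c_{(n)}$ vanishes on $\phi(V)$, and we must show that it is zero. This
is clear for $n\leq-2$.

Let $F^N$ be Li's filtration of $B$ \cite{Li2}. Let $B^N$ be the span of the
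elements $b^1_{(-1)}\cdots b^N_{(-1)}b$ with $b^i\in\ker\chi$ and $b\in B$. For any
$c\in B$ and $n\geq-1$, the functional $\chi\circ c_{(n)}$ vanishes on $F^{n+2}$,
since $c_{(n)}F^{n+2}\subset F^1$. It also vanishes on $B^{n+2}$. Indeed,
$\chi\circ c_{(-1)}=\chi(c)\chi$, and for $n\geq0$ and $b\in\ker\chi$ we have
\[
 \chi\circ c_{(n)}b_{(-1)}=\chi\circ[c_{(n)},b_{(-1)}]
 =\sum_{j=0}^n\binom nj\chi\circ(c_{(j)}b)_{(n-1-j)},
\]
so that induction on $n$ applies.

It remains to prove that $B=\phi(V)+B^N+F^N$ for all $N$. Let $\mathfrak a$ be the
maximal ideal of $R_B=B/F^1$ defined by $\chi$. By hypothesis,
$R_B=\phi(R_V)+\mathfrak a^l$ for all $l$. The differential algebra $\gr^FB$ is
generated by $R_B$, and $\partial^j\mathfrak a^l\subset\mathfrak a^{l-j}\gr^FB$.
Hence $\gr^iB=\phi(\gr^iV)+\mathfrak a^N\gr^iB$, and so
$F^i\subset\phi(V)+B^N+F^{i+1}$ for all $i$.
\end{proof}

Let $\fm$ be a standard Levi subalgebra, $\fg=\bar\fu\oplus\fm\oplus\fu$ the
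triangular decomposition, $\fp=\fm\oplus\bar\fu$ and $U=\exp\fu$. Let $\cM_\fu$ be
the Weyl vertex algebra of $\fu$. The Feigin--Frenkel homomorphism
\begin{equation}\label{eq:FF}
 w^\fp\colon\cV(\fg)\to\cM_\fu\otimes\cV(\fz(\fm))\otimes\cV(\fm')
\end{equation}
preserves the conformal degree and the $\fh$-weight, see \cite[Section 6.3]{F} and
\cite[Section 3.5]{AFK}. On associated varieties it induces the map
$T^*U\times\fm\simeq U\times\fp\to\fg$, $(u,x)\mapsto\Ad(u)x$. This map is \'etale
at $(1,x)$ for $x$ in
\[
 \fm^\circ=\{x\in\fm;\ \ad x\text{ is invertible on }\fg/\fm\}.
\]
The first two factors in \eqref{eq:FF} are simple. So for an ideal $I$ of
$\cV(\fg)$, the ideal generated by $w^\fp(I)$ is
$\cM_\fu\otimes\cV(\fz(\fm))\otimes I_\fm$ for an ideal $I_\fm$ of $\cV(\fm')$.

\begin{proposition}\label{prop:levi}
We have $X(I)\cap\fm^\circ\subset\fz(\fm)+X(I_\fm)\subset X(I)$. Consequently
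\[
 X(I)=\bigcup_{(\fm,\cO)}\overline{G.(\fz(\fm)+\cO)},
\]
where $\fm$ runs over the standard Levi subalgebras and $\cO$ over the nilpotent
orbits in $X(I_\fm)$. If a member of this union is an irreducible component of
$X(I)$, then $\overline\cO$ is an irreducible component of $X(I_\fm)$.
\end{proposition}

\begin{proof}
The first inclusion follows from Lemma \ref{lem:etale}, and the second from the
definition of $I_\fm$. Every element of $\fg$ is conjugate to one whose semisimple
part has a standard Levi subalgebra $\fm$ as its centralizer. Such an element lies
in $\fm^\circ$, which gives the union.

Let $Z\subset\fm'$ be closed, irreducible and stable under the Levi subgroup
$G_\fm$. As $G\times_{G_\fm}\fm^\circ\to\fg$ is \'etale, the irreducible variety
$\overline{G.(\fz(\fm)+Z)}$ has dimension $\dim\fg-\dim\fm'+\dim Z$. Apply this to
$\overline\cO$ and to a component of $X(I_\fm)$ containing it to get the last
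assertion.
\end{proof}

\subsection{Nilpotent points and highest weight modules}

\begin{proposition}\label{prop:nilp}
Let $f\in X(I)$ be nilpotent. There is $\mu\in\widetilde W\rho$ such that $L(\mu)$
is a $\cV(\fg)/I$-module and $f\in\Var(\mu)$.
\end{proposition}

\begin{proof}
We may replace $I$ by the largest submodule on which the evaluation at $f$
vanishes. Then $V=\cV(\fg)/I$ is the tensor product of the analogous quotients for
the simple ideals, so we may suppose $\fg$ simple. Conjugate $f$ so that it is
distinguished in a standard Levi subalgebra $\fm$, with neutral element
$h_f\in\fh\cap\fm'$.

Write $\ch V$ as a combination of characters of Weyl modules, with coefficients
$a_\lambda$. Let $\chi_\lambda$ be the characters of their top components. Then
\[
 \frac{K_V(x,t)}{\Phi_t(x)R(x/t)}
 =\sum_\lambda a_\lambda\,\sq^{|\lambda+\rho|^2/2}\chi_\lambda(e^{x/t})
\]
is entire in $x$. By \cite[Section 4]{A2}, the Drinfeld--Sokolov cohomology of $V$
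with respect to $f$ is concentrated in degree zero, and it is non-zero because
$f\in X_V$. By the Euler--Poincar\'e principle \cite{KRW}, its character is, up to a
power of $\sq$, the character of the universal $\mathcal W$-algebra times the
restriction of the above series to $x\in h_f/2+\fz(\fm)$. So this restriction is
not identically zero for some $t$.

It follows that at a general point of $h_f/2+\fz(\fm)$, the lowest order term of
$K_V(\cdot\,,t)$ is a multiple of that of $R(x/t)$. The latter is proportional to the
product of the positive roots of $\fm$ vanishing on $h_f$. By (S3) it generates the
Springer representation $E'$ of $W_\fm$ attached to $f$.

Since $f$ is even in $\fm$, there is $\gamma\in P^\vee\cap(h_f/2+\fz(\fm))$. Let $n$
be the translate of $n_V$ by $-\gamma$, and let $\varepsilon\in\C[W_\fm]$ be the
central idempotent of $E'$. The convolution of $n$ with $\Phi_t$ is
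$K_V(x+\gamma,t)$, and $W_\fm$ fixes $\fz(\fm)$ pointwise. Hence
$\varepsilon n\neq0$. By Lemma \ref{lem:stable}, we get $\varepsilon n_M\neq0$ for
some $V$-module $M=L(\mu)$ with $\mu\in\widetilde W\rho$.

By \eqref{eq:layers}, we have $\varepsilon(R\ch N)\neq0$ for a composition factor $N$
of some $M_m$. So $\Sol(\Ann N)$ has a simple submodule $E$ whose restriction to
$W_\fm$ contains $E'$. By (S2) the module $E$ occurs in $H(f)$. By (S1) and Lemma
\ref{lem:sol}, we conclude that $f\in\Var\Ann N\subset\Var(\mu)$.
\end{proof}

\begin{theorem}\label{thm:zhu}
For every ideal $I$ of $\cV(\fg)$, the variety $X(I)$ is a finite union of closures
of Jordan classes, and $X(I)=\Var[I]$.
\end{theorem}

\begin{proof}
The first assertion is part of Proposition \ref{prop:levi}. On Zhu algebras,
$w^\fp$ induces a filtered homomorphism whose associated graded is the pullback
along $U\times\fp\to\fg$. It sends $[I]$ into the ideal generated by $[I_\fm]$, so
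$\fz(\fm)+\Var[I_\fm]\subset\Var[I]$. By Proposition \ref{prop:nilp}, the variety
$\Var[I_\fm]$ contains all nilpotent points of $X(I_\fm)$. Proposition
\ref{prop:levi} now gives $X(I)\subset\Var[I]$.
\end{proof}

\begin{lemma}\label{lem:finite}
Let $L(gy\lambda)$ be a $\cV(\fg)/I$-module. Suppose that $X(I)$ consists of
nilpotent elements, or that $\Var(gy\lambda)$ is an irreducible component of
$X(I)$. Then the two-sided cell of $y$ is finite.
\end{lemma}

\begin{proof}
Let $H$ be as in Lemma \ref{lem:based}\,(i). By Lemma \ref{lem:stable}, the ideals
$\Ann\bar L(gz\lambda)$, $z\in H$, contain $[I]$. It suffices to show that they have
finitely many infinitesimal characters, for then $H$ is finite. In the first case
this holds because $[I]$ contains an ideal of finite codimension of the center of
$U(\fg)$.

Consider the second case. The stabilizer $W'$ of $g^{-1}(0)\in\overline{A^\sharp}$
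is a standard parabolic subgroup of $W^\sharp$, and $gW'g^{-1}$ is the integral Weyl
group of each $\bar L(gz\lambda)$. Write $z=z_1z_2$ as in (C4). Then
$gz_2\lambda\in gP$ is dominant for its integral roots. The element $z_1$ is longest
in its coset modulo the stabilizer of $z_2\lambda$ in $W'$, because $z$ is longest
in $zW^\sharp_\lambda$. By (C4) and (P1), we get $\Var(gz\lambda)=\Var(gy\lambda)$
for $z\in H$. This variety is a component of $\Var[I]$. By (P2), each
$\Ann\bar L(gz\lambda)$ is then a minimal prime over $[I]$, and there are only
finitely many of these.
\end{proof}

\subsection{Associated varieties of simple affine vertex algebras}

From now on $I$ is the maximal ideal of $\cV(\fg)$, and $(\fl,h)$ is the
Bala--Carter pair of $\bO$, with $\fl$ standard and $h$ dominant for $\fl$. By Lemma
\ref{lem:orbit}\,(iii) and (S4), the orbit $\bO_\fl$ is the distinguished orbit of
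$\fl^\sharp$ with neutral element $h$.

\begin{lemma}\label{lem:compare}
Let $\fm$ be a standard Levi subalgebra, and let $L(gy\lambda)$ be a simple
$\cV(\fm')/I_\fm$-module such that $y$ lies in a finite two-sided cell for $\fm'$.
Then
\[
 \cO_y=\cO_{w_\lambda}=\bO_\fm\subset\bO\qquad\text{and}\qquad y\sim_Lw_\lambda.
\]
\end{lemma}

\begin{proof}
Fix $x\in A$. Its projections $x_\fl$ and $x_\fm$ to $\fl'$ and $\fm'$ lie in the
corresponding alcoves. By \eqref{eq:FF}, the bigraded space $\cL(\fg)$ is a
subquotient of $\cM_\fu\otimes\cL(\fl)$, with $\fu$ attached to $\fl$. In
\eqref{eq:ch}, the character of the free fields cancels the factors of $D$ that do
not come from $\fl'$. Hence, by Lemma \ref{lem:vacuum} and Proposition
\ref{prop:asymp} for $\fl'$,
\[
 K_{\cL(\fg)}(x,t)\leq CK_{\cL(\fl')}(x_\fl,t)=O(e^{-\pi^2|h|^2t/2}).
\]

Put $\mu=gy\lambda$. Through \eqref{eq:FF} for $\fm$, the tensor product of the Weyl
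vertex algebra, a Fock module and $L(\mu)$ is an $\cL(\fg)$-module. The product of
the highest weight vectors is a highest weight vector for $\widehat\fg_\kappa$.
Varying the Fock module, we see that $L(\mu+\zeta)$ is an $\cL(\fg)$-module for
every $\zeta\in\fz(\fm)$. Choose $\zeta$ as in \eqref{eq:generic}. Then Lemma
\ref{lem:bound} and \eqref{eq:KLK} give
\[
 K_y(\lambda,g^{-1}x_\fm,t)=O(t^Ne^{-\pi^2|h|^2t/2})
\]
for some $N$. By Proposition \ref{prop:harnack}, we obtain $|h_y|\geq|h|$.

On the other hand, (C1) and Lemma \ref{lem:orbit} give
$\cO_y\subset\overline{\cO_{w_\lambda}}\subset\overline{\bO_\fm}\subset\overline\bO$.
The assertion on orbits follows from (S4), and then $y\sim_Lw_\lambda$ by (C1).
\end{proof}

\begin{lemma}\label{lem:components}
Every irreducible component of $X_{\cL(\fg)}$ has the form
$\overline{G.(\fz(\fm)+Z)}$, where
\begin{enumerate}[label=\roman*)]
\item the orbit $\bO_\fm$ is distinguished in $\fm^\sharp$ and contained in $\bO$;
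\item the variety $Z$ is an irreducible component of $X_{\cL(\fm')}$, and
$Z=\Var(gy\lambda_0)$ for an $\cL(\fm')$-module $L(gy\lambda_0)$ with $y\in\Gamma$.
\end{enumerate}
Here $\lambda_0$ and $\Gamma$ are those of $\fm'$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:levi}, the component is $\overline{G.(\fz(\fm)+Z)}$ for a
nilpotent orbit closure $Z$ which is a component of $X(I_\fm)$. Proposition
\ref{prop:nilp} provides a $\cV(\fm')/I_\fm$-module $L(gy\lambda_0)$ with
$Z\subset\Var(gy\lambda_0)\subset X(I_\fm)$. The middle variety is irreducible, so
it equals $Z$. By Lemma \ref{lem:finite}, the two-sided cell of $y$ is finite. Lemma
\ref{lem:compare} and (C1) give (i) and $y\in\Gamma$. By Lemmas \ref{lem:vacuum} and
\ref{lem:stable}, the module $L(gy\lambda_0)$ is an $\cL(\fm')$-module. Hence
$Z\subset X_{\cL(\fm')}\subset X(I_\fm)$, which gives (ii).
\end{proof}

\begin{proposition}\label{prop:dist}
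Suppose that $\bO$ is distinguished. Then $\bO$ is small, $L(h/2)$ is an
$\cL(\fg)$-module, and $X_{\cL(\fg)}=\Var J_{h/2}$.
\end{proposition}

\begin{proof}
Put $\nu=h/2\in\Xi$. In Lemma \ref{lem:components} we must have $\fm=\fg$. So
$X_{\cL(\fg)}$ is nilpotent, and each component $\overline\cO$ of it equals
$\Var(gy\lambda_0)$ for an $\cL(\fg)$-module $M=L(gy\lambda_0)$ with $y\in\Gamma$.
By Proposition \ref{prop:asymp}, we may apply Proposition \ref{prop:leading} to $M$
with $F(x)=F_y(g^{-1}x)$.

The function $F(z/2\pi i)$ is a combination of the $e^{(w\nu,z)}$ with polynomial
coefficients. By Harish-Chandra's formula and Proposition \ref{prop:leading}\,(i), it
lies in $\Sol(J)$ for
\[
 J=[I]+U(\fg)\,\mathfrak c_\nu^N,
\]
where $\mathfrak c_\nu$ is the maximal ideal of the center given by $\nu$ and $N$ is
large. As $F\neq0$, the ideal $J$ is proper. Hence $[I]\subset J_\nu$, so $L(\nu)$ is
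an $\cL(\fg)$-module and $\Var J_\nu\subset X_{\cL(\fg)}$. By Proposition
\ref{prop:leading}\,(ii), the module $E_\cO$ occurs in $\Sol(J)$. Lemma \ref{lem:sol}
gives $\cO\subset\Var J$. It remains to prove that $\bO$ is small and that
$\Var J=\Var J_\nu$.

Lemmas \ref{lem:finite} and \ref{lem:compare}, applied to $L(\nu)$, give
$\cO(\nu)=\bO$. By (S3), the groups $W_h\subset W(\nu)$ then have the same number of
reflections. So no root takes a non-zero integer value on $\nu$. Consider a simple
ideal of $\fg$ with highest root $\theta$, and let $S$ be the set of its positive
roots $\alpha$ with $p_\alpha=p_\theta$. The roots $\alpha^\sharp$, $\alpha\in S$,
are all the positive roots, or all the short positive roots, of a simple ideal of
$\fg^\sharp$. In both cases $\theta^\sharp$ is reached from a simple root by adding
simple roots one at a time within this set. Simple roots of $\fg^\sharp$ take the
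values $0$ and $1$ on $\nu$, and the value $p_\theta$ is never attained along the
chain. Hence $\theta^\sharp(\nu)<p_\theta$, that is $\theta(\nu)<1$. Thus $\bO$ is
small and $\nu\in\overline A$.

We can now write $\nu=g_1\lambda$ with $g_1$ and $\lambda$ as in \eqref{eq:gyl}. The
group $W^\sharp_\lambda=g_1^{-1}W_hg_1$ lies in the stabilizer $W'\subset W^\sharp$
of $g_1^{-1}(0)$. By (P1), each minimal prime over $J$ is $\Ann\bar L(g_1z\lambda)$
with $z\in W'$ and $z\leq_Lw_\lambda$. Then $L(g_1z\lambda)$ is an $\cL(\fg)$-module,
so $z\sim_Lw_\lambda$ by Lemmas \ref{lem:finite} and \ref{lem:compare}. By (C4),
applied to the inverses, the same relation holds in $W'$. So
$\Var(g_1z\lambda)=\Var(\nu)$ by (P1), and $\Var J=\Var J_\nu$.
\end{proof}

\begin{theorem}\label{thm:main}
The orbit $\bO$ is small and its closure contains every small orbit. Let $\cO_\fl$
be the dense orbit in the variety of the maximal ideal $J_{h/2}$ of $U(\fl')$. Then
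\[
 X_{\cV_\kappa(\fg)}=\overline{G.(\fz(\fl)+\cO_\fl)}.
\]
\end{theorem}

\begin{proof}
Proposition \ref{prop:dist} for $\fl'$ shows that $\bO$ is small. Let $(\fm,h_1)$ be
the Bala--Carter pair of a small orbit, with $\fm$ standard. Then $W_\fm(h_1/2)$ is
the stabilizer of $h_1$ in $W_\fm$. By (S3), the orbit $\cO(h_1/2)$ of $\fm^\sharp$ is
the distinguished orbit with neutral element $h_1$. It lies in $\overline\bO$ by Lemma
\ref{lem:orbit}.

Consider a component $\overline{G.(\fz(\fm)+Z)}$ as in Lemma \ref{lem:components},
and let $h_\fm$ be a neutral element of $\bO_\fm$. By part (i) of that lemma,
$(\fm,h_\fm)$ is a Bala--Carter pair of $\bO$, so it is $W$-conjugate to $(\fl,h)$.
By part (ii) and Proposition \ref{prop:dist} for $\fm'$, the variety $Z$ is that of
the maximal ideal of $U(\fm')$ with infinitesimal character $h_\fm/2$. Hence every
component equals $\overline{G.(\fz(\fl)+\cO_\fl)}$.
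\end{proof}

At the levels with $k+h^\vee\notin\Q_{>0}$ the associated variety is $\fg$ or the
nilpotent cone. Both are irreducible, which completes the proof of Main Theorem
\ref{mainA}.


\section{Free field realizations of simple affine vertex algebras}

In this section $\fg$ is simple. We apply Theorem \ref{thm:main} to the
homomorphisms \eqref{eq:FF} and make it explicit in type $E$.

\subsection{Simplicity of the image}

\begin{theorem}\label{thm:free}
Let $\fm$ be a standard Levi subalgebra. The homomorphism
$\cV^\kappa(\fg)\to\cM_\fu\otimes\cL(\fm)$ induced by $w^\fp$ has image
$\cV_\kappa(\fg)$ if and only if $\bO\cap\fm^\sharp\neq\emptyset$.
\end{theorem}

\begin{proof}
The image is simple if and only if $I_\fm$ is proper, that is $0\in X(I_\fm)$. By
Proposition \ref{prop:levi}, this means that $\fz(\fm)\subset X(I)$. By Theorem
\ref{thm:main}, we have $X(I)\cap\fh=W\fz(\fl)$. So the condition says that $\fm$
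contains a $W$-conjugate of $\fl$. The conjugates of $\fl^\sharp$ are exactly the
minimal Levi subalgebras that meet $\bO$.
\end{proof}

Suppose that the level of $\cV(\fm')$ is zero. This is the hypothesis of \cite{AFK},
and the image above is the vertex algebra denoted there by $\cN^\kappa_\fp(\fg)$.

\begin{corollary}
Under this hypothesis the following conditions are equivalent:
\begin{enumerate}[label=\roman*)]
\item the vertex algebra $\cN^\kappa_\fp(\fg)$ is simple;
\item the orbit $\bO$ contains the regular nilpotent elements of $\fm^\sharp$;
\item the variety $X_{\cV_\kappa(\fg)}$ is the closure $\overline{G.\fz(\fm)}$ of
the Dixmier sheet of $\fp$.
\end{enumerate}
\end{corollary}

\begin{proof}
At level zero the Weyl vector of $\fm'$ lies in the open alcove, so $\bO_\fm$ is the
regular orbit. By Lemma \ref{lem:orbit}\,(iii), if $\bO$ meets $\fm^\sharp$ then it
contains $\bO_\fm$. Thus (i) and (ii) are equivalent by Theorem \ref{thm:free}. If
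(ii) holds, we may take $\fl=\fm$, and $\cO_\fl=\{0\}$ because $\cL(\fm')=\C$. This
gives (iii). Finally, (iii) implies $\fz(\fm)\subset X(I)$ and hence (i).
\end{proof}

\subsection{Lie algebras of type $E$}

For simply-laced $\fg$ and $k+h^\vee=p/q$, the orbit $\bO$ is the dense orbit in
$\{e\in\fg^\sharp;\ (\ad e)^{2p}=0\}$, and it is listed in \cite{A2,SYZ1}. Table
\ref{tab:E} gives the cases in type $E$ where it is neither zero nor distinguished.
The Bala--Carter label shows the type of $\fl$.

\begin{table}[ht]
\centering
\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|c|c|c|}
\hline
$p$ & $2$ & $3$ & $4$ & $5$ & $7$ & $8$ & $9$\\ \hline
$E_6$ & $3A_1$ & $2A_2+A_1$ & $D_4(a_1)$ & $A_4+A_1$ & & $D_5$ & \\ \hline
$E_7$ & $4A_1$ & $2A_2+A_1$ & $A_3+A_2+A_1$ & $A_4+A_2$ & $A_6$ & & $E_6(a_1)$\\ \hline
$E_8$ & $4A_1$ & $2A_2+2A_1$ & $2A_3$ & $A_4+A_3$ & $A_6+A_1$ & $A_7$ & \\ \hline
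\end{tabular}
\caption{Non-zero, non-distinguished orbits $\bO$ in type $E$}
\label{tab:E}
\end{table}

Let $q=1$. For the entries $D_4(a_1)$ and $E_6(a_1)$, the orbit $\cO_\fl$ is the
minimal orbit of $\fl'$. For all other entries $h/2$ is the Weyl vector of $\fl'$, so
$\cO_\fl=\{0\}$ and $X_{\cV_\kappa(\fg)}$ is the closure of a Dixmier sheet. The
entry $D_5$ is the case $\fg=\mathfrak e_6$, $k=-4$ of \cite{AFK}.


\end{document}
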